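\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\La}{{\mathcal L}}
\newcommand{\Sc}{{\mathcal S}}
\newcommand{\Mv}{{\mathcal M}}
\newcommand{\Nv}{{\mathcal N}}
\newcommand{\Rv}{{\mathcal R}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\Ell}{\mathrm{L}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
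\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\title[Uniform approximation in Schatten--von Neumann ideals]{The uniform approximation property for Schatten--von Neumann ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $p\in[1,\infty]$ with $p\neq 2$. We prove that the Schatten--von Neumann ideal $\Sc_{p}$ fails the uniform approximation property, which extends a theorem of Szankowski from $p>80$ to the full range. The result follows from trace estimates of the form
\begin{align*}
\Big|\frac{1}{n}\sum_{i=1}^{n}\frac{\tr(u_{i}^{*}T(u_{i}))}{N}-\frac{\Tr T}{N^{2}}\Big|\leq \epsilon\norm{T}_{\La(\Sc_{p}^{N})}\qquad(T\in\La(\Sc_{p}^{N})),
\end{align*}
where the number of unitary $N\times N$ matrices $u_{1},\ldots,u_{n}$ is bounded independently of $N$. We also obtain a single finite von Neumann algebra whose $\Ell_{p}$-spaces fail the approximation property for all $p\in(1,\infty)\setminus\{2\}$.

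The proofs rest on estimates for Schur multipliers on $\La(\ell_{p})$. These estimates show in addition that the uniformity function of $\ell_{p}$ grows at least like $\exp(n^{c/\log\log n})$.
\end{abstract}

\maketitle

\section{Introduction}

Let a Banach space $X$, a number $K\geq 1$ and $n\in\N$ be given. We consider those $k\in\N$ for which every subspace $E\subseteq X$ of dimension at most $n$ admits an operator $T$ on $X$ with
\begin{align}\label{uap_Intro}
Tx=x\quad(x\in E),\qquad \norm{T}_{\La(X)}\leq K,\qquad \rank T\leq k.
\end{align}
The smallest such $k$ is denoted by $k_{X}(K,n)$, and $k_{X}(K,n):=\infty$ if there is none. One calls $k_{X}$ the \emph{uniformity function} of $X$, and $X$ has the \emph{uniform approximation property} if there is a $K$ such that $k_{X}(K,n)<\infty$ for all $n$. This paper is concerned with \eqref{uap_Intro} for $X=\ell_{p}$ and, above all, for the Schatten--von Neumann ideals $X=\Sc_{p}$.

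The property goes back to Pe{\l}czy\'{n}ski and Rosenthal \cite{PR}, who established it for the classical $\Ell_{p}$-spaces. The size of their uniformity functions was investigated by Figiel, Johnson and Schechtman \cite{FJS} and by Bourgain \cite{Bourgain}. For $p\in(1,\infty)\setminus\{2\}$, Bourgain proved that this function admits an exponential upper bound but no polynomial one, and he left its precise behaviour open.

The noncommutative case is different. Szankowski showed in \cite{Sz81} that $\La(\ell_{2})$ fails the approximation property, and in \cite{Sz84} that $\Sc_{p}$ fails the uniform approximation property for $p>80$ (hence, by duality, also for $p<80/79$). By passing to ultrapowers one obtains noncommutative $\Ell_{p}$-spaces without the approximation property for these $p$, see \cite{JR}. It is a long-standing question whether the same holds for every $p\neq 2$ (cf.~\cite{PX,JR}), and we are not aware of any improvement of Szankowski's range.

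More is known for the operator space versions of the approximation property. Lafforgue and de la Salle \cite{LdlS} proved that for each $p\neq 2$ the completely bounded approximation property fails for the $\Ell_{p}$-spaces associated with certain lattices of large rank. See also \cite{dLdlS}, and see \cite{SL3} for recent positive results on lattices in $\mathrm{SL}_{3}$. However, the arguments in \cite{LdlS,dLdlS} need complete boundedness in order to reduce an operator to a multiplier, so they do not apply to the merely bounded operators in \eqref{uap_Intro}.

We settle the question for all $p$. In Section \ref{approximation} we show (see Theorem \ref{main theorem}) that for every $p\in[1,\infty]\setminus\{2\}$ and $K\geq 1$ there is an $n\in\N$ such that
\begin{align}\label{main_Intro}
k_{\Sc_{p}}(K,n)=\infty.
\end{align}
Hence $\Sc_{p}$ has the uniform approximation property if and only if $p=2$. Moreover, in Theorem \ref{no AP} we construct a finite von Neumann algebra $\Nv$ with separable predual such that $\Ell_{p}(\Nv)$ fails Grothendieck's approximation property, and therefore has no Schauder basis, for all $p\in(1,\infty)\setminus\{2\}$ simultaneously.

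Both results come from an estimate for matrices (see Theorem \ref{matrix theorem}). For $p\neq 2$ and $\epsilon>0$ there are unitary $N\times N$ matrices $u_{1},\ldots,u_{n}$, with $N$ arbitrarily large and with $n$ bounded in terms of $p$ and $\epsilon$ alone, such that
\begin{align}\label{trace_Intro}
\Big|\frac{1}{n}\sum_{i=1}^{n}\frac{\tr(u_{i}^{*}T(u_{i}))}{N}-\frac{\Tr T}{N^{2}}\Big|\leq \epsilon\norm{T}_{\La(\Sc_{p}^{N})}
\end{align}
for every linear operator $T$ on the $N\times N$ matrices. So an operator of moderate norm which fixes these few matrices must have rank proportional to $N^{2}$.

We also obtain a result in the commutative setting. In Theorem \ref{lp theorem} we prove that, for $p\in(1,\infty)\setminus\{2\}$, each $K\geq 1$ and all large $n$,
\begin{align}\label{lp_Intro}
k_{\ell_{p}}(K,n)\geq \exp\big(n^{c/\log\log n}\big),
\end{align}
where $c>0$ depends only on $p$. This strengthens the lower bound from \cite{Bourgain} and excludes, for instance, every quasi-polynomial estimate. It does not determine the exact growth of $k_{\ell_{p}}$, since a gap with the exponential upper bound remains (see Problem \ref{problem}).

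We share our multiplier setting with Rozendaal, Sukochev and Tomskova \cite{RST}, who proved commutator estimates on $\La(\ell_{p},\ell_{q})$ that are false on Hilbert space. They view the relevant operators as Schur multipliers, that is, as discrete double operator integrals. They then use Bennett's theorem \cite{Bennett} on the repetition of rows and columns to reduce a whole family of multipliers to one model matrix, the triangular truncation. We apply Bennett's theorem on $\La(\ell_{p})$ with another model: the matrix with entries $1$ on the diagonal and $z$ elsewhere. For $p\neq 2$, but not for $p=2$, it is a contractive multiplier for all $z$ in a complex disc around $0$. From this we deduce that the identity matrix of size $d$ is close, in the multiplier norm, to a matrix of rank far smaller than any power of $d$.

Several other ingredients are borrowed as well. The use of averaged traces is due to Enflo \cite{Enflo}, and Walsh functions already provide the examples in \cite{Bourgain}. Cauchy estimates for a holomorphic family of product operators are familiar from Pisier's work on $K$-convexity \cite{Pisier}. The sign vectors in Section \ref{diagonal} are a strengthened form of the small-bias sets of Naor and Naor \cite{NN}, which are likewise built from codes. Finally, the iteration in Section \ref{matrix estimates} is modelled on the zig-zag product of Reingold, Vadhan and Wigderson \cite{RVW} and its version for unitary matrices \cite{BST}. Those papers control a spectral gap, whereas \eqref{trace_Intro} concerns all bounded operators on $\Sc_{p}^{N}$.

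\section{Notation and terminology}\label{notation}

Scalars are complex, and $\log$ is the logarithm to base $2$. We write $\La(X)$ for the bounded operators on a Banach space $X$, and $p^{*}$ for the exponent conjugate to $p\in[1,\infty]$. If $X$ is finite-dimensional then $\Tr T$ is the trace of $T\in\La(X)$. Since the eigenvalues of $T$ are bounded by its norm,
\begin{align}\label{trace and rank}
\abs{\Tr T}\leq \norm{T}_{\La(X)}\rank T.
\end{align}

For a finite set $\Gamma$ we identify operators on $\ell_{p}(\Gamma)$ with matrices indexed by $\Gamma\times\Gamma$, and $\I_{\Gamma}$ is the identity matrix. The duality between $\ell_{p}(\Gamma)$ and $\ell_{p^{*}}(\Gamma)$ is $\langle\xi,\eta\rangle:=\sum_{x\in\Gamma}\xi_{x}\eta_{x}$. We put $\ell_{p}^{d}:=\ell_{p}(\{1,\ldots,d\})$. The field with two elements is $\F_{2}$.

The algebra of $N\times N$ matrices is $M_{N}$. It has matrix units $e_{ij}$, trace $\tr$ and normalized trace $\tau:=\tr/N$. Endowed with the norm $\norm{x}_{p}:=(\tr\abs{x}^{p})^{1/p}$, or with the operator norm if $p=\infty$, it is denoted by $\Sc_{p}^{N}$. The ideal $\Sc_{p}\subseteq\La(\ell_{2})$ is defined by the same norm, and $\Sc_{\infty}$ consists of the compact operators. We identify $M_{Nd}$ with $M_{N}\otimes M_{d}$ and write $x\in M_{Nd}$ as $x=\sum_{i,j=1}^{d}[x]_{ij}\otimes e_{ij}$, with blocks $[x]_{ij}\in M_{N}$.

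\section{Preliminaries}\label{preliminaries}

\subsection{Approximation properties}\label{approximation properties}

A Banach space has the \emph{approximation property} if its identity operator can be approximated uniformly on compact sets by operators of finite rank. By a theorem of Grothendieck (see \cite{Casazza}), in a reflexive space with the approximation property the approximating operators can be taken to be contractions.

All our lower bounds for uniformity functions are obtained from the following version of Enflo's trace argument.

\begin{lemma}\label{trace criterion}
Let $Z$ be a finite-dimensional subspace of a Banach space $X$ which is the range of a contractive projection, and let $K\geq1$. Suppose that $z_{1},\ldots,z_{n}\in Z$ and $z_{1}^{*},\ldots,z_{n}^{*}\in Z^{*}$ satisfy $z_{i}^{*}(z_{i})=1$ for all $i$, and that
\begin{align*}
\Big|\frac{1}{n}\sum_{i=1}^{n}z_{i}^{*}(Sz_{i})-\frac{\Tr S}{\dim Z}\Big|\leq\frac{1}{2K}\norm{S}_{\La(Z)}\qquad(S\in\La(Z)).
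\end{align*}
Then $k_{X}(K,n)\geq \dim Z/(2K)$.
\end{lemma}
\begin{proof}
Let $P$ be a contractive projection onto $Z$, and let $T\in\La(X)$ have norm at most $K$ and fix $z_{1},\ldots,z_{n}$. The operator $S:=PT|_{Z}$ fixes these vectors as well. By assumption $\abs{\Tr S}\geq\frac{1}{2}\dim Z$, and \eqref{trace and rank} gives $\rank T\geq\rank S\geq\dim Z/(2K)$.
\end{proof}

\subsection{Schur multipliers}\label{Schur multipliers}

Let $\Gamma$ be a finite set and $p\in[1,\infty]$. For matrices $M$ and $S$ indexed by $\Gamma\times\Gamma$, let $M\ast S$ be their entrywise product. Following \cite{Bennett,RST}, we put
\begin{align*}
\norm{M}_{(p,p)}:=\sup\big\{\norm{M\ast S}_{\La(\ell_{p}(\Gamma))}\;\big|\;\norm{S}_{\La(\ell_{p}(\Gamma))}\leq 1\big\}.
\end{align*}
This norm is submultiplicative with respect to $\ast$. The multiplier $\I_{\Gamma}$ is the projection onto the diagonal matrices, and $\norm{\I_{\Gamma}}_{(p,p)}=1$. For $p\in\{1,\infty\}$ the norm of $S$ is a maximum of absolute column or row sums, so that $\norm{M}_{(p,p)}=\max_{x,y}\abs{M(x,y)}$.

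Given a map $\pi:\Gamma\to\Gamma'$ between finite sets and a matrix $M$ indexed by $\Gamma'\times\Gamma'$, define
\begin{align*}
M^{\pi}(x,y):=M(\pi(x),\pi(y))\qquad(x,y\in\Gamma).
\end{align*}
Thus $M^{\pi}$ arises from $M$ by deleting and repeating rows and columns. The next lemma is contained in \cite[Theorem 4.1]{Bennett}, see also \cite[Section 6.1]{RST}. We include the short proof.

\begin{lemma}\label{repetition}
For all $\pi$ and $M$ as above, $\norm{M^{\pi}}_{(p,p)}\leq\norm{M}_{(p,p)}$.
\end{lemma}
\begin{proof}
Fix $S\in\La(\ell_{p}(\Gamma))$, $\xi\in\ell_{p}(\Gamma)$ and $\eta\in\ell_{p^{*}}(\Gamma)$. For $j\in\Gamma'$ write the restriction of $\xi$ to $\pi^{-1}(j)$ as $\alpha_{j}\xi^{j}$, where $\alpha_{j}$ is its norm and $\xi^{j}$ is supported in $\pi^{-1}(j)$ and has norm at most $1$. Define $\beta_{j}$ and $\eta^{j}$ in the same way from $\eta$. Then $\norm{\alpha}_{p}=\norm{\xi}_{p}$ and $\norm{\beta}_{p^{*}}=\norm{\eta}_{p^{*}}$. Since the sets $\pi^{-1}(j)$ are disjoint, the matrix $S'(i,j):=\langle S\xi^{j},\eta^{i}\rangle$ has norm at most $\norm{S}$ on $\ell_{p}(\Gamma')$. The lemma now follows from the identity $\langle(M^{\pi}\ast S)\xi,\eta\rangle=\langle(M\ast S')\alpha,\beta\rangle$.
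\end{proof}

\section{Double operator integrals and multiplier estimates}\label{multiplier estimates}

This section contains the only part of the argument in which the assumption $p\neq 2$ is used directly.

\subsection{Double operator integrals}\label{double operator integrals}

The double operator integrals in \cite[Section 4.1]{RST} are estimated through the supremum norms of the factors in an integral representation of the symbol. For diagonal operators on $\ell_{p}$, norms in $\Ell_{p}$ and $\Ell_{p^{*}}$ suffice. This is a classical observation, see \cite{Herz,Bennett}.

\begin{lemma}\label{doi}
Let $p\in(1,\infty)$, let $\Gamma$ be a finite set and let $(\Omega,\mu)$ be a probability space. Suppose that
\begin{align*}
M(x,y)=\int_{\Omega}g_{x}(\omega)f_{y}(\omega)\,\ud\mu(\omega)\qquad(x,y\in\Gamma),
\end{align*}
where $\norm{f_{y}}_{\Ell_{p}(\mu)}\leq1$ and $\norm{g_{x}}_{\Ell_{p^{*}}(\mu)}\leq 1$ for all $x,y\in\Gamma$. Then $\norm{M}_{(p,p)}\leq1$.
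\end{lemma}
\begin{proof}
Let $f(\omega)$ and $g(\omega)$ be the diagonal matrices with entries $f_{y}(\omega)$ and $g_{x}(\omega)$. Then $M\ast S=\int_{\Omega}g(\omega)Sf(\omega)\,\ud\mu(\omega)$. By H\"{o}lder's inequality,
\begin{align*}
\abs{\langle(M\ast S)\xi,\eta\rangle}\leq\norm{S}\Big(\int_{\Omega}\norm{f(\omega)\xi}_{p}^{p}\ud\mu(\omega)\Big)^{1/p}\Big(\int_{\Omega}\norm{g(\omega)\eta}_{p^{*}}^{p^{*}}\ud\mu(\omega)\Big)^{1/p^{*}},
\end{align*}
and the right-hand side is at most $\norm{S}\norm{\xi}_{p}\norm{\eta}_{p^{*}}$.
\end{proof}

For a finite set $\Sigma$ and $z\in\C$, let $J_{\Sigma,z}$ be the matrix indexed by $\Sigma\times\Sigma$ which is given by
\begin{align*}
J_{\Sigma,z}(x,y):=\left\{\begin{array}{ll}
1&\textrm{if }x=y\\
z&\textrm{if }x\neq y
\end{array}.\right.
\end{align*}

\begin{proposition}\label{disc}
For each $p\in[1,\infty]\setminus\{2\}$ there is a $\rho>0$ such that $\norm{J_{\Sigma,z}}_{(p,p)}\leq1$ for all finite sets $\Sigma$ and all $z\in\C$ with $\abs{z}\leq\rho$.
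\end{proposition}
\begin{proof}
For $p\in\{1,\infty\}$ one can take $\rho=1$, so let $p\in(1,\infty)\setminus\{2\}$. Let $W$ be the set of $z\in\C$ such that $\norm{J_{\Sigma,z}}_{(p,p)}\leq 1$ for every $\Sigma$. Then $1\in W$, and $W$ is convex because $J_{\Sigma,z}$ is an affine function of $z$.

Put $r:=2^{p/2}$ and fix $\zeta\in\C$ with $\abs{\zeta}=2$. Let $h$ be a random variable which equals $1$ with probability $r/(r+1)$ and $\zeta$ with probability $1/(r+1)$, and set $A:=\E\abs{h}^{p}$. Take independent copies $h_{x}$ of $h$, for $x\in\Sigma$, and define
\begin{align*}
f_{y}:=A^{-1/p}h_{y},\qquad g_{x}:=A^{-1/p^{*}}\overline{h_{x}}\,\abs{h_{x}}^{p-2}.
\end{align*}
These are unit vectors in $\Ell_{p}$ and $\Ell_{p^{*}}$, and $\E(g_{x}f_{x})=1$. For $x\neq y$, independence gives
\begin{align*}
\E(g_{x}f_{y})=\frac{(r+\zeta)(r+2^{p-2}\overline{\zeta})}{A(r+1)^{2}}=:z(\zeta).
\end{align*}
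Hence $z(\zeta)\in W$ by Lemma \ref{doi}.

Since $p\neq2$, the number $r$ lies strictly between $2$ and $2^{p-1}$. Therefore $z(-2)$ is a negative real number. Moreover, the imaginary part of $z(\pm 2i)$ is a positive multiple of $\pm(2-2^{p-1})\neq0$. So $W$ contains a real interval with $0$ in its interior, as well as a point on either side of the real axis. By convexity it contains a neighbourhood of $0$.
\end{proof}

\begin{definition}\label{admissible}
An integer $b\geq2$ is \emph{admissible} for $p\in[1,\infty]$ if the conclusion of Proposition \ref{disc} holds with $\rho=2/b$.
\end{definition}

Every $p\neq2$ has an admissible integer. The objects constructed below depend on $p$ only through $b$, a fact which is needed in Theorem \ref{no AP}.

\subsection{Estimates for the Hamming distance}\label{Hamming}

Let $\Sigma$ be a finite set and $D\in\N$. For $x,y\in\Sigma^{D}$, let $\operatorname{dist}(x,y)$ be the number of $i\in\{1,\ldots,D\}$ with $x_{i}\neq y_{i}$.

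\begin{proposition}\label{Hamming estimate}
Let $b$ be admissible for $p$, and let $\Delta\in\N$. Let $\Gamma\subseteq\Sigma^{D}$ be such that $\operatorname{dist}(x,y)>\Delta$ for all distinct $x,y\in\Gamma$. Then
\begin{align*}
\Big\|\big(b^{-\operatorname{dist}(x,y)}\big)_{x,y\in\Gamma}-\I_{\Gamma}\Big\|_{(p,p)}\leq 2^{-\Delta}.
\end{align*}
\end{proposition}
\begin{proof}
For $z\in\C$ let $H_{z}(x,y):=z^{\operatorname{dist}(x,y)}$ for $x,y\in\Gamma$, where $0^{0}:=1$. If $\pi_{i}:\Gamma\to\Sigma$ is the $i$-th coordinate map, then
\begin{align*}
H_{z}=J_{\Sigma,z}^{\pi_{1}}\ast\cdots\ast J_{\Sigma,z}^{\pi_{D}}.
\end{align*}
By Lemma \ref{repetition}, $\norm{H_{z}}_{(p,p)}\leq1$ for $\abs{z}\leq 2/b$. Now $H_{z}=\sum_{j=0}^{D}z^{j}A_{j}$, where $A_{j}$ is the indicator matrix of the pairs at distance $j$. Cauchy's formula on the circle $\abs{z}=2/b$ shows that $\norm{A_{j}}_{(p,p)}\leq(b/2)^{j}$. We have $A_{0}=\I_{\Gamma}$, and $A_{j}=0$ for $1\leq j\leq\Delta$ by assumption. Hence
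\begin{equation*}
\norm{H_{1/b}-\I_{\Gamma}}_{(p,p)}\leq\sum_{j>\Delta}b^{-j}(b/2)^{j}=2^{-\Delta}.\qedhere
\end{equation*}
\end{proof}

\section{The diagonal projection on $\La(\ell_{p})$}\label{diagonal}

Our next aim is to approximate the identity matrix, in the norm $\norm{\cdot}_{(p,p)}$, by matrices of very small rank. We write $\I_{L}$ for the identity matrix indexed by $\F_{2}^{L}$.

\subsection{Reduction of the index set}

We first approximate $\I_{L}$ by an average of matrices that arise from a smaller identity matrix by repetition of rows and columns. For this we need the Gilbert--Varshamov bound, in the following crude form.

\begin{lemma}\label{code}
Let $m,D,\Delta\in\N$. There is an $\F_{2}$-linear subspace $\Gamma\subseteq(\F_{2}^{m})^{D}$ of dimension at least $mD-D-m\Delta$ such that $\operatorname{dist}(x,y)>\Delta$ for all distinct $x,y\in\Gamma$.
\end{lemma}
\begin{proof}
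The set $B:=\{x\mid\operatorname{dist}(x,0)\leq\Delta\}$ has at most $2^{D}2^{m\Delta}$ elements. Let $\Gamma$ be maximal among the subspaces that meet $B$ only in $0$. If there were a $v\notin\Gamma+B$, then $\Gamma\cup(v+\Gamma)$ would be a larger such subspace. Hence $\Gamma+B=(\F_{2}^{m})^{D}$, and $\abs{\Gamma}\geq 2^{mD}/\abs{B}$.
\end{proof}

\begin{lemma}\label{reduction}
Let $b\geq2$, $\Delta\geq1$ and $L$ be integers, put $D:=8b\Delta$, and suppose that $L\geq 8bD$. There are an integer $L'\leq(1-\frac{1}{8b})L$ and linear maps $\pi_{t}:\F_{2}^{L}\to\F_{2}^{L'}$, for $t\in\{1,\ldots,b\}^{D}$, such that
\begin{align*}
\Big\|b^{-D}\sum_{t}\I_{L'}^{\pi_{t}}-\I_{L}\Big\|_{(p,p)}\leq 3\cdot2^{-\Delta}
\end{align*}
for every $p$ for which $b$ is admissible.
\end{lemma}
\begin{proof}
Let $m:=\lceil L/(D-2\Delta)\rceil$. Then $m\geq L/D\geq 8b$, so that $D\leq m\Delta$. The subspace $\Gamma$ from Lemma \ref{code} therefore has dimension at least $m(D-2\Delta)\geq L$. Choose an injective linear map $c:\F_{2}^{L}\to\Gamma$. Put $L':=m(D-4\Delta)$, and note that
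\begin{align*}
L'\leq\frac{D-4\Delta}{D-2\Delta}\,L+D\leq\Big(1-\frac{1}{4b}\Big)L+D\leq\Big(1-\frac{1}{8b}\Big)L.
\end{align*}

Let $t$ be uniformly distributed in $\{1,\ldots,b\}^{D}$. Let $\sigma_{t}(x)$ be obtained from $c(x)\in(\F_{2}^{m})^{D}$ by deleting the coordinates $i$ for which $t_{i}=1$. Let $E_{t}(x,y):=1$ if $\sigma_{t}(x)=\sigma_{t}(y)$, and $E_{t}(x,y):=0$ otherwise. The equality $\sigma_{t}(x)=\sigma_{t}(y)$ holds precisely when all coordinates in which $c(x)$ and $c(y)$ differ are deleted. So $\E E_{t}(x,y)=b^{-\operatorname{dist}(c(x),c(y))}$, and Proposition \ref{Hamming estimate} yields
\begin{align}\label{erasures}
\norm{\E E_{t}-\I_{L}}_{(p,p)}\leq2^{-\Delta}.
\end{align}

If at least $4\Delta$ coordinates are deleted, then $\sigma_{t}(x)$ consists of at most $L'$ elements of $\F_{2}$. In that case let $\pi_{t}(x)\in\F_{2}^{L'}$ be $\sigma_{t}(x)$ padded with zeros, so that $\I_{L'}^{\pi_{t}}=E_{t}$. For all other $t$ put $\pi_{t}:=0$. The number of deleted coordinates is binomially distributed with mean $8\Delta$. By Chernoff's inequality, it is smaller than $4\Delta$ with probability at most $e^{-\Delta}$. Since $E_{t}$ and $\I_{L'}^{\pi_{t}}$ have multiplier norm at most $1$ by Lemma \ref{repetition},
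\begin{align*}
\big\|\E\,\I_{L'}^{\pi_{t}}-\E E_{t}\big\|_{(p,p)}\leq 2e^{-\Delta}.
\end{align*}
Together with \eqref{erasures} this proves the lemma.
\end{proof}

\subsection{Approximation by sign vectors}

For a finite sequence $\Lambda=(a_{1},\ldots,a_{n})$ in $\F_{2}^{L}$, possibly with repetitions, write $\abs{\Lambda}:=n$ and
\begin{align*}
M_{\Lambda}(x,y):=\frac{1}{n}\sum_{i=1}^{n}(-1)^{a_{i}\cdot x}(-1)^{a_{i}\cdot y}\qquad(x,y\in\F_{2}^{L}).
\end{align*}

\begin{theorem}\label{low rank}
For each integer $b\geq2$ there is a constant $C_{b}\geq 1$ with the following property. For all $L\geq2$ and $\delta\in(0,\frac{1}{2}]$ one can find a sequence $\Lambda$ in $\F_{2}^{L}$ with
\begin{align}\label{size}
\log\abs{\Lambda}\leq C_{b}\,\log L\cdot\log(\delta^{-1}\log L),
\end{align}
such that $\norm{M_{\Lambda}-\I_{L}}_{(p,p)}\leq\delta$ for every $p$ for which $b$ is admissible.
\end{theorem}
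\begin{proof}
Put $s:=\lceil 8b\log L\rceil$, $\Delta:=\lceil\log(3s/\delta)\rceil$ and $D:=8b\Delta$. Let $L_{0}:=L$. As long as $L_{j}\geq 8bD$, apply Lemma \ref{reduction} to $L_{j}$ and call the resulting integer $L_{j+1}$. Since $(1-\frac{1}{8b})^{s}L\leq1$, we arrive at $L_{r}<8bD$ for some $r\leq s$.

Let $\Lambda_{r}$ list all elements of $\F_{2}^{L_{r}}$, so that $M_{\Lambda_{r}}=\I_{L_{r}}$. Suppose that $\Lambda_{j+1}$ has been defined, and let $\pi_{t}:\F_{2}^{L_{j}}\to\F_{2}^{L_{j+1}}$ be the maps from Lemma \ref{reduction}. Let $\Lambda_{j}$ list the vectors $\pi_{t}^{\top}a$, where $t\in\{1,\ldots,b\}^{D}$, $a$ runs through $\Lambda_{j+1}$ and $\pi_{t}^{\top}$ is the transpose of $\pi_{t}$. Then
\begin{align*}
M_{\Lambda_{j}}-\I_{L_{j}}=b^{-D}\sum_{t}\big(M_{\Lambda_{j+1}}-\I_{L_{j+1}}\big)^{\pi_{t}}+\Big(b^{-D}\sum_{t}\I_{L_{j+1}}^{\pi_{t}}-\I_{L_{j}}\Big).
\end{align*}
By Lemmas \ref{repetition} and \ref{reduction},
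\begin{align*}
\big\|M_{\Lambda_{j}}-\I_{L_{j}}\big\|_{(p,p)}\leq\big\|M_{\Lambda_{j+1}}-\I_{L_{j+1}}\big\|_{(p,p)}+3\cdot2^{-\Delta}.
\end{align*}
Hence $\Lambda:=\Lambda_{0}$ satisfies $\norm{M_{\Lambda}-\I_{L}}_{(p,p)}\leq 3s2^{-\Delta}\leq\delta$. Finally,
\begin{align*}
\log\abs{\Lambda}\leq sD\log b+8bD.
\end{align*}
This implies \eqref{size}, because $s\leq 9b\log L$ and $\log(\delta^{-1}\log L)\geq1$.
\end{proof}

\begin{corollary}\label{signs}
Let $b$, $L$ and $\delta$ be as in Theorem \ref{low rank}, and let $1\leq d\leq2^{L}$. There are vectors $\theta^{1},\ldots,\theta^{n}\in\{-1,1\}^{d}$, with $\log n$ bounded by the right-hand side of \eqref{size}, such that
\begin{align}\label{sign estimate}
\Big|\frac{1}{n}\sum_{i=1}^{n}\frac{\langle S\theta^{i},\theta^{i}\rangle}{d}-\frac{\Tr S}{d}\Big|\leq\delta\norm{S}_{\La(\ell_{p}^{d})}\qquad(S\in\La(\ell_{p}^{d}))
\end{align}
for every $p$ for which $b$ is admissible.
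\end{corollary}
\begin{proof}
Let $\Lambda=(a_{1},\ldots,a_{n})$ be as in Theorem \ref{low rank}, and let $\pi:\{1,\ldots,d\}\to\F_{2}^{L}$ be injective. Put $\theta^{i}_{x}:=(-1)^{a_{i}\cdot\pi(x)}$ and $M:=(M_{\Lambda}-\I_{L})^{\pi}$. Then $\norm{M}_{(p,p)}\leq\delta$ by Lemma \ref{repetition}. The left-hand side of \eqref{sign estimate} equals $d^{-1}\abs{\langle(M\ast S)\mathbf{1},\mathbf{1}\rangle}$, where $\mathbf{1}:=(1,\ldots,1)$, and $\norm{\mathbf{1}}_{p}\norm{\mathbf{1}}_{p^{*}}=d$.
\end{proof}

\subsection{The uniformity function of $\ell_{p}$}

\begin{theorem}\label{lp theorem}
Let $p\in(1,\infty)\setminus\{2\}$, and let $X=\ell_{p}$ or $X=\Ell_{p}(0,1)$. There is a $c>0$, depending only on $p$, such that for each $K\geq1$ and all sufficiently large $n$,
\begin{align*}
k_{X}(K,n)\geq\exp\big(n^{c/\log\log n}\big).
\end{align*}
\end{theorem}
\begin{proof}
Let $b$ be admissible for $p$, and put $c:=1/(4C_{b})$, $\delta:=1/(2K)$ and $L:=\lfloor n^{2c/\log\log n}\rfloor$. For large $n$ we have $L\geq 2$ and $\log(\delta^{-1}\log L)\leq2\log\log n$, so the right-hand side of \eqref{size} is at most $\log n$. Corollary \ref{signs} with $d:=2^{L}$ thus provides at most $n$ sign vectors that satisfy \eqref{sign estimate}. The space $X$ contains a contractively complemented isometric copy $Z$ of $\ell_{p}^{d}$. Lemma \ref{trace criterion}, with $z_{i}:=\theta^{i}$ and $z_{i}^{*}:=\theta^{i}/d$, gives $k_{X}(K,n)\geq 2^{L}/(2K)$. For large $n$ this exceeds $\exp(n^{c/\log\log n})$.
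\end{proof}

\begin{remark}
The sign vectors in this proof are Walsh functions. So the lower bound is attained on translation invariant subspaces over the Cantor group, which is the setting considered in \cite{Bourgain}.
\end{remark}

The factor $\log\log n$ appears because the errors from about $\log L$ applications of Lemma \ref{reduction} are added up. We do not know whether it can be removed.

\begin{problem}\label{problem}
Let $p\in(1,\infty)\setminus\{2\}$ and $K>1$. Is there a $c>0$ such that $k_{\ell_{p}}(K,n)\geq\exp(n^{c})$ for all large $n$?
\end{problem}

\section{Matrix estimates}\label{matrix estimates}

We now turn to operators on $\Sc_{p}^{N}$. Here Corollary \ref{signs} can be applied again and again, until the number of test vectors no longer depends on the dimension.

\subsection{Sequences of unitary matrices}

Let $p\in[1,\infty]$. For a finite sequence $\mathbf{u}=(u_{1},\ldots,u_{n})$ of unitaries in $M_{N}$, define
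\begin{align}\label{defect}
\epsilon_{p}(\mathbf{u}):=\sup\Big\{\Big|\frac{1}{n}\sum_{i=1}^{n}\tau(u_{i}^{*}T(u_{i}))-\frac{\Tr T}{N^{2}}\Big|\;\Big|\;\norm{T}_{\La(\Sc_{p}^{N})}\leq1\Big\}.
\end{align}
We begin with two lemmas about operators on $M_{Nd}=M_{N}\otimes M_{d}$. The first one transfers Corollary \ref{signs} to this algebra. Below, a \emph{uniform} sign vector is a random vector which is uniformly distributed in $\{-1,1\}^{d}$.

\begin{lemma}\label{transfer}
Let $\theta^{1},\ldots,\theta^{n}\in\{-1,1\}^{d}$ satisfy \eqref{sign estimate}. Let $v,w\in M_{Nd}$ be unitary, and put $y(\xi):=v(1\otimes\diag\xi)w$ for $\xi\in\C^{d}$. Let $\theta$ be a uniform sign vector. Then, for all $T\in\La(\Sc_{p}^{Nd})$,
\begin{align*}
\Big|\frac{1}{n}\sum_{i=1}^{n}\tau\big(y(\theta^{i})^{*}T(y(\theta^{i}))\big)-\E\,\tau\big(y(\theta)^{*}T(y(\theta))\big)\Big|\leq\delta\norm{T}_{\La(\Sc_{p}^{Nd})}.
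\end{align*}
\end{lemma}
\begin{proof}
The linear map $y:\ell_{p}^{d}\to\Sc_{p}^{Nd}$ has norm $N^{1/p}$. Define $Q:\Sc_{p}^{Nd}\to\ell_{p}^{d}$ by
\begin{align*}
(Qx)_{i}:=\frac{1}{N}\tr\,[v^{*}xw^{*}]_{ii}\qquad(1\leq i\leq d).
\end{align*}
For $x\in M_{Nd}$ and $\eta\in\C^{d}$ we have
\begin{align}\label{adjoint}
\langle Qx,\overline{\eta}\rangle=\frac{1}{N}\tr\big(y(\eta)^{*}x\big).
\end{align}
Since $\norm{y(\eta)}_{p^{*}}=N^{1/p^{*}}\norm{\eta}_{p^{*}}$, H\"{o}lder's inequality gives $\norm{Q}\leq N^{-1/p}$. Hence $S:=Q\circ T\circ y\in\La(\ell_{p}^{d})$ satisfies $\norm{S}\leq\norm{T}$. By \eqref{adjoint},
\begin{align*}
\tau\big(y(\xi)^{*}T(y(\xi))\big)=\frac{\langle S\xi,\xi\rangle}{d}\qquad(\xi\in\{-1,1\}^{d}).
\end{align*}
As $\E\langle S\theta,\theta\rangle=\Tr S$, the assertion is \eqref{sign estimate} for $S$.
\end{proof}

The second lemma encodes a whole sequence $\mathbf{g}=(g_{1},\ldots,g_{d})$ of unitaries in $M_{N}$ in one unitary of larger size. Let $F\in M_{d}$ be the Fourier matrix, a unitary whose entries all have modulus $d^{-1/2}$. For $\alpha,\beta,\gamma\in\{-1,1\}^{d}$ put
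\begin{align}\label{zigzag}
y(\alpha,\beta,\gamma):=\big(1\otimes(\diag\alpha)F\big)\Big(\sum_{a=1}^{d}g_{a}\otimes e_{aa}\Big)\big(1\otimes(\diag\beta)F(\diag\gamma)\big).
\end{align}
This is a unitary in $M_{Nd}$.

\begin{lemma}\label{encoding}
Let $\alpha$, $\beta$ and $\gamma$ be independent uniform sign vectors, and write $y:=y(\alpha,\beta,\gamma)$. Then, for all $T\in\La(\Sc_{p}^{Nd})$,
\begin{align*}
\Big|\E\,\tau(y^{*}T(y))-\frac{\Tr T}{(Nd)^{2}}\Big|\leq\epsilon_{p}(\mathbf{g})\norm{T}_{\La(\Sc_{p}^{Nd})}.
\end{align*}
\end{lemma}
\begin{proof}
Define $T_{0}\in\La(\Sc_{p}^{N})$ by
\begin{align*}
T_{0}(x):=\frac{1}{d^{2}}\sum_{i,j=1}^{d}[T(x\otimes e_{ij})]_{ij}\qquad(x\in M_{N}).
\end{align*}
The map $x\mapsto x\otimes e_{ij}$ is isometric and taking the $(i,j)$-block is contractive, so $\norm{T_{0}}\leq\norm{T}$. Computing traces in the basis of matrix units gives $\Tr T_{0}=d^{-2}\Tr T$.

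Next, expand \eqref{zigzag} as
\begin{align*}
y=\sum_{i,a,j=1}^{d}c_{iaj}\;g_{a}\otimes e_{ij},\qquad c_{iaj}:=\alpha_{i}\beta_{a}\gamma_{j}F_{ia}F_{aj}.
\end{align*}
The random variables $c_{iaj}$ are pairwise orthogonal, and $\abs{c_{iaj}}^{2}=d^{-2}$. Therefore
\begin{align*}
\E\,\tau(y^{*}T(y))&=\frac{1}{Nd}\sum_{i,a,j=1}^{d}\frac{1}{d^{2}}\tr\big(g_{a}^{*}[T(g_{a}\otimes e_{ij})]_{ij}\big)=\frac{1}{d}\sum_{a=1}^{d}\tau(g_{a}^{*}T_{0}(g_{a})).
\end{align*}
By \eqref{defect}, this differs from $\Tr T_{0}/N^{2}=\Tr T/(Nd)^{2}$ by at most $\epsilon_{p}(\mathbf{g})\norm{T_{0}}$.
\end{proof}

\begin{proposition}\label{step}
Let $\mathbf{g}$ be a sequence of $d$ unitaries in $M_{N}$, and let $\theta^{1},\ldots,\theta^{n}\in\{-1,1\}^{d}$ satisfy \eqref{sign estimate}. Let $\mathbf{u}$ be the sequence of the $n^{3}$ unitaries $y(\theta^{i},\theta^{j},\theta^{k})\in M_{Nd}$, for $1\leq i,j,k\leq n$. Then
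\begin{align*}
\epsilon_{p}(\mathbf{u})\leq\epsilon_{p}(\mathbf{g})+3\delta.
\end{align*}
\end{proposition}
\begin{proof}
Let $T\in\La(\Sc_{p}^{Nd})$ be a contraction, and start with $\E\,\tau(y^{*}T(y))$ as in Lemma \ref{encoding}. Replace $\alpha$, then $\beta$, and then $\gamma$ by an independent random vector $\theta^{i}$, with $i$ uniformly distributed in $\{1,\ldots,n\}$. When two of the three vectors are fixed, \eqref{zigzag} has the form $v(1\otimes\diag\xi)w$ as a function of the third vector $\xi$, with $v$ and $w$ unitary. We apply Lemma \ref{transfer} conditionally on the two fixed vectors, and find that each replacement changes the expectation by at most $\delta$. After the three replacements the expectation is the average of $\tau(u^{*}T(u))$ over $\mathbf{u}$. Lemma \ref{encoding} completes the proof.
\end{proof}

\subsection{Dimension-independent trace estimates}

\begin{theorem}\label{matrix theorem}
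Let $b\geq2$ be an integer and let $\epsilon>0$. There is an $n\in\N$ with the following property. For arbitrarily large $N$ one can find a sequence $\mathbf{u}$ of at most $n$ unitaries in $M_{N}$ such that $\epsilon_{p}(\mathbf{u})\leq\epsilon$ for every $p\in[1,\infty]$ for which $b$ is admissible.
\end{theorem}
\begin{proof}
For $d\geq4$, apply Corollary \ref{signs} with $L:=\lceil\log d\rceil$ and $\delta:=1/\log d$, and let $n(d)$ be the number of sign vectors obtained. By \eqref{size}, $\log n(d)=O((\log\log d)^{2})$ as $d\to\infty$. So we can choose $n\geq4$ such that
\begin{align*}
\frac{6}{\log n}\leq\epsilon\qquad\textrm{and}\qquad n(d)^{3}\leq\sqrt{d}\quad\textrm{for all }d\geq n.
\end{align*}

Let $d_{0}\geq n$ be arbitrary. Put $N_{0}:=1$, and let $\mathbf{u}_{0}$ consist of $d_{0}$ copies of $1\in M_{1}$. Then $\epsilon_{p}(\mathbf{u}_{0})=0$. Suppose that $\mathbf{u}_{j}$ is a sequence of $d_{j}\geq n$ unitaries in $M_{N_{j}}$. Proposition \ref{step} provides a sequence $\mathbf{u}_{j+1}$ of $d_{j+1}:=n(d_{j})^{3}\leq\sqrt{d_{j}}$ unitaries of size $N_{j+1}:=N_{j}d_{j}$, with
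\begin{align*}
\epsilon_{p}(\mathbf{u}_{j+1})\leq\epsilon_{p}(\mathbf{u}_{j})+\frac{3}{\log d_{j}}.
\end{align*}
The construction depends on $p$ only through $b$. We stop at the first index $r\geq1$ for which $d_{r}<n$. For $0\leq j<r$,
\begin{align*}
\log d_{j}\geq 2^{r-1-j}\log d_{r-1}\geq 2^{r-1-j}\log n.
\end{align*}
Hence
\begin{align*}
\epsilon_{p}(\mathbf{u}_{r})\leq\sum_{j=0}^{r-1}\frac{3}{\log d_{j}}\leq\frac{6}{\log n}\leq\epsilon.
\end{align*}
The sequence $\mathbf{u}:=\mathbf{u}_{r}$ has fewer than $n$ terms, and these are matrices of size $N_{r}\geq d_{0}$. Since $d_{0}$ was arbitrary, the theorem follows.
\end{proof}

\begin{remark}\label{p=2}
No such estimate holds for $p=2$. Indeed, if $\mathbf{u}$ consists of $n$ unitaries in $M_{N}$, then the orthogonal projection onto their span shows that $\epsilon_{2}(\mathbf{u})\geq1-n/N^{2}$. In particular, no integer is admissible for $p=2$.
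\end{remark}

\section{Approximation properties of noncommutative $\Ell_{p}$-spaces}\label{approximation}

It remains to draw the infinite-dimensional consequences of Theorem \ref{matrix theorem}.

\subsection{Schatten--von Neumann ideals}

\begin{theorem}\label{main theorem}
Let $p\in[1,\infty]\setminus\{2\}$ and $K\geq1$. There is an $n\in\N$ such that $k_{X}(K,n)=\infty$ for every Banach space $X$ which contains, for each $N\in\N$, a contractively complemented isometric copy of $\Sc_{p}^{N}$. In particular, $k_{\Sc_{p}}(K,n)=\infty$.
\end{theorem}
\begin{proof}
By Proposition \ref{disc} there is an integer $b$ which is admissible for $p$. Let $n$ be as in Theorem \ref{matrix theorem}, for $\epsilon:=1/(2K)$, and let $\mathbf{u}$ be one of the sequences in $M_{N}$ given by that theorem. Apply Lemma \ref{trace criterion} with $Z:=\Sc_{p}^{N}$, $z_{i}:=u_{i}$ and $z_{i}^{*}:=\tau(u_{i}^{*}\,\cdot\,)$. Since $k_{X}(K,\cdot)$ is non-decreasing, this yields $k_{X}(K,n)\geq N^{2}/(2K)$, and $N$ can be taken arbitrarily large. The last assertion holds because compression to the upper left $N\times N$ corner is a contractive projection on $\Sc_{p}$.
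\end{proof}

Orthogonal projections show that $k_{X}(1,n)\leq n$ for a Hilbert space $X$. So we arrive at the following characterization.

\begin{corollary}\label{characterization}
Let $p\in[1,\infty]$. The ideal $\Sc_{p}$ has the uniform approximation property if and only if $p=2$.
\end{corollary}

\subsection{Finite von Neumann algebras}

Let $\Mv$ be a von Neumann algebra with a faithful normal tracial state $\tau$, and let $p\in(1,\infty)$. The space $\Ell_{p}(\Mv)$ is the completion of $\Mv$ in the norm $\tau(\abs{x}^{p})^{1/p}$. We use the following standard facts, for which we refer to \cite{PX}. The dual of $\Ell_{p}(\Mv)$ is $\Ell_{p^{*}}(\Mv)$ under the pairing $\tau(wx)$, and in particular $\Ell_{p}(\Mv)$ is reflexive. For each von Neumann subalgebra $\Nv\subseteq\Mv$, the trace-preserving conditional expectation extends to a contractive projection $E_{\Nv}$ from $\Ell_{p}(\Mv)$ onto $\Ell_{p}(\Nv)$.

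Let $\Rv$ be the hyperfinite $\mathrm{II}_{1}$ factor. It contains a unital copy of each $M_{N}$, and the norm which $\Ell_{p}(\Rv)$ induces on $M_{N}$ is a multiple of that of $\Sc_{p}^{N}$. So Theorem \ref{main theorem} applies to $X=\Ell_{p}(\Rv)$.

Fix a free ultrafilter $\U$ on $\N$. The tracial ultrapower $\Rv^{\U}$ is the algebra of bounded sequences $(x^{s})_{s\in\N}$ in $\Rv$, modulo those for which $\lim_{\U}\norm{x^{s}}_{\Ell_{2}(\Rv)}=0$. If $(x^{s})_{s\in\N}$ represents $x\in\Rv^{\U}$, then $\tau(x)=\lim_{\U}\tau(x^{s})$ and
\begin{align}\label{ultranorm}
\norm{x}_{\Ell_{q}(\Rv^{\U})}=\lim_{\U}\norm{x^{s}}_{\Ell_{q}(\Rv)}\qquad(1\leq q<\infty).
\end{align}

\begin{theorem}\label{no AP}
There is a von Neumann subalgebra $\Nv\subseteq\Rv^{\U}$ with separable predual such that, for every $p\in(1,\infty)\setminus\{2\}$, the space $\Ell_{p}(\Nv)$ fails the approximation property.
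\end{theorem}
\begin{proof}
For each integer $b\geq2$, apply Theorem \ref{matrix theorem} with $\epsilon:=\frac{1}{4}$. After passing to a subsequence, we obtain an $n\in\N$, sizes $N_{s}\to\infty$ and unitaries $u_{1}^{s},\ldots,u_{n}^{s}\in M_{N_{s}}\subseteq\Rv$, all depending on $b$, such that
\begin{align}\label{chosen unitaries}
\epsilon_{p}\big((u_{1}^{s},\ldots,u_{n}^{s})\big)\leq\tfrac{1}{4}\qquad(s\in\N)
\end{align}
whenever $b$ is admissible for $p$. Let $u_{i}\in\Rv^{\U}$ be represented by $(u_{i}^{s})_{s\in\N}$. Let $\Nv$ be generated by all these unitaries, for all $b\geq 2$. Then $\Nv$ is countably generated, hence it has a separable predual.

Now fix $p\in(1,\infty)\setminus\{2\}$ and an admissible $b$, with corresponding unitaries $u_{1},\ldots,u_{n}$. Suppose that $\Ell_{p}(\Nv)$ has the approximation property. By Grothendieck's theorem from Section \ref{approximation properties}, there is a finite rank contraction on $\Ell_{p}(\Nv)$ which moves each $u_{i}$ by less than $\frac{1}{8}$. Since $\Nv$ is dense in $\Ell_{p}(\Nv)$ and in $\Ell_{p^{*}}(\Nv)$, a small perturbation of it has the form
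\begin{align}\label{finite rank}
T(x)=\sum_{l=1}^{k}\tau(w_{l}x)v_{l},\qquad v_{l},w_{l}\in\Nv,
\end{align}
and satisfies $\norm{T}\leq2$ and $\norm{T(u_{i})-u_{i}}_{\Ell_{p}(\Nv)}\leq\frac{1}{4}$ for all $i$. In particular,
\begin{align}\label{large}
\Big|\frac{1}{n}\sum_{i=1}^{n}\tau(u_{i}^{*}T(u_{i}))\Big|\geq\frac{3}{4}.
\end{align}
On $\Ell_{p}(\Rv^{\U})$, formula \eqref{finite rank} defines the operator $TE_{\Nv}$, which also has norm at most $2$.

Choose bounded representatives $(v_{l}^{s})_{s\in\N}$ and $(w_{l}^{s})_{s\in\N}$ of $v_{l}$ and $w_{l}$. Define uniformly bounded operators $T_{s}$ on $\Ell_{p}(\Rv)$ by $T_{s}(x):=\sum_{l=1}^{k}\tau(w_{l}^{s}x)v_{l}^{s}$. We claim that
\begin{align}\label{lifting}
\lim_{\U}\norm{T_{s}}_{\La(\Ell_{p}(\Rv))}\leq2.
\end{align}
To see this, let $x^{s}$ be a unit vector in $\Ell_{p}(\Rv)$ with $\norm{T_{s}(x^{s})}_{\Ell_{p}(\Rv)}\geq\norm{T_{s}}-\frac{1}{s}$. By H\"{o}lder's inequality and \eqref{ultranorm}, $w\mapsto\lim_{\U}\tau(w^{s}x^{s})$ is a well-defined functional on $\Rv^{\U}$, and it is contractive for the norm of $\Ell_{p^{*}}(\Rv^{\U})$. It is therefore given by some $x\in\Ell_{p}(\Rv^{\U})$ of norm at most $1$. In particular $\lim_{\U}\tau(w_{l}^{s}x^{s})=\tau(w_{l}x)$ for each $l$. Using \eqref{ultranorm} again,
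\begin{align*}
\lim_{\U}\norm{T_{s}(x^{s})}_{\Ell_{p}(\Rv)}=\Big\|\sum_{l=1}^{k}\tau(w_{l}x)v_{l}\Big\|_{\Ell_{p}(\Rv^{\U})}\leq2,
\end{align*}
which proves \eqref{lifting}.

Finally, let $T_{s}'$ be the restriction of $E_{M_{N_{s}}}T_{s}$ to $M_{N_{s}}$. This operator has rank at most $k$, and its norm on $\Sc_{p}^{N_{s}}$ is at most $\norm{T_{s}}$. Also, $\tau(u^{*}T_{s}'(u))=\tau(u^{*}T_{s}(u))$ for $u\in M_{N_{s}}$. Applying \eqref{chosen unitaries} and \eqref{trace and rank} to $T_{s}'$, we obtain
\begin{align*}
\Big|\frac{1}{n}\sum_{i=1}^{n}\tau\big((u_{i}^{s})^{*}T_{s}(u_{i}^{s})\big)\Big|\leq\Big(\frac{1}{4}+\frac{k}{N_{s}^{2}}\Big)\norm{T_{s}}_{\La(\Ell_{p}(\Rv))}.
\end{align*}
Along $\U$ the left-hand side tends to the left-hand side of \eqref{large}. By \eqref{lifting}, the limit of the right-hand side is at most $\frac{1}{2}$. This contradicts \eqref{large}.
\end{proof}

The approximation property passes to complemented subspaces, and it is implied by the existence of a Schauder basis. This gives the following.

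\begin{corollary}\label{no basis}
Let $\Nv$ be as in Theorem \ref{no AP}, and let $p\in(1,\infty)\setminus\{2\}$. Then $\Ell_{p}(\Nv)$ is a separable noncommutative $\Ell_{p}$-space without a Schauder basis, and $\Ell_{p}(\Rv^{\U})$ fails the approximation property.
\end{corollary}

\end{document}
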